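\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\eps{\varepsilon}
\def\R{\mathcal{R}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\one{\mathbf{1}}

\title{The sharp constant for epsilon-nets\\ and its attainment in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_d(\eps)$ be the least integer such that every range space of VC-dimension at most $d$ has an $\eps$-net with at most $f_d(\eps)$ points. Koml\'os, Pach, and Woeginger (1992) showed that, for fixed $d\ge2$, the ratio of $f_d(\eps)$ to $\frac1\eps\ln\frac1\eps$ lies asymptotically between $d-2+\frac2{d+2}$ and $d$. Pach and Tardos found geometric range spaces that require $\Omega\left(\frac1\eps\ln\frac1\eps\right)$ points, and Hoshen and Samotij (2026) obtained the same order of magnitude for lines in the plane.

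\smallskip

We prove that $f_d(\eps)=(d-1+o(1))\frac1\eps\ln\frac1\eps$ for every $d\ge2$, and that this value is attained by planar point sets with graphs of polynomials of degree less than $d$ as ranges. In particular, the worst-case size of an $\eps$-net for lines in the plane is $(1+o(1))\frac1\eps\ln\frac1\eps$, and no range space of VC-dimension $2$ is asymptotically worse. The same formula holds for half-spaces in $\mathbb{R}^5$.
\end{abstract}

\section{Introduction}

A {\em range space} $(X,\R)$ consists of a finite set $X$ of {\em points} and a family $\R$ of sets, called {\em ranges}. A subset of $X$ is an {\em $\eps$-net} if it meets every range $R$ with $|R\cap X|\ge\eps|X|$. The {\em VC-dimension} of the space is the maximum size of a set $A\subseteq X$ all of whose subsets have the form $R\cap A$ with $R\in\R$. We write $f_d(\eps)$ for the worst-case size of a smallest $\eps$-net in a space of VC-dimension at most $d$.

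Building on the work of Vapnik and Chervonenkis \cite{VC}, Haussler and Welzl \cite{HW} proved that $f_d(\eps)=O_d\left(\frac1\eps\ln\frac1\eps\right)$. The leading constant was later confined to an interval of length less than $2$.

\medskip
\noindent{\bf Theorem A.} (Koml\'os, Pach, Woeginger \cite{KPW}) {\em For fixed $d\ge2$ and $\eps\to0$,
$$d-2+\frac2{d+2}-o(1)\le\frac{f_d(\eps)}{\frac1\eps\ln\frac1\eps}\le d+o(1).$$}

The lower bound comes from random hypergraphs, and for twenty years it was unclear whether anything like it can occur in geometry. Alon \cite{Al} gave the first superlinear geometric bound, for lines in the plane. Pach and Tardos \cite{PT} reached the order $\frac1\eps\ln\frac1\eps$ with spaces of VC-dimension $2$ defined by axis-parallel rectangles (in the dual setting), by boxes in $\mathbb{R}^4$, and by half-spaces in $\mathbb{R}^4$. Kupavskii, Mustafa, and Pach \cite{KMP} extended the last of these results to $\Omega\left(\frac m\eps\ln\frac1\eps\right)$ for half-spaces in $\mathbb{R}^m$, $m\ge4$.

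For lines, Balogh and Solymosi \cite{BSo} raised Alon's bound to $\frac1\eps\left(\ln\frac1\eps\right)^{1/3-o(1)}$, and Balogh and Samotij \cite{BSa} improved the exponent $1/3$ to $1/2$. The right order of magnitude was found very recently.

\medskip
\noindent{\bf Theorem B.} (Hoshen, Samotij \cite{HS}) {\em There is a constant $c>0$ such that, for arbitrarily small $\eps>0$, some finite planar point set has no $\eps$-net for lines with fewer than $\frac c\eps\ln\frac1\eps$ points.}
\medskip

These results leave two questions open. What is the constant in Theorem~A? And do geometric range spaces at least enjoy a smaller constant than arbitrary ones of the same VC-dimension?

\subsection{New bounds}

We answer both questions, for every $d\ge2$. Let $\R_d$ be the family of graphs of real polynomials of degree less than $d$, so that $\R_2$ consists of the non-vertical lines. Two members of $\R_d$ have fewer than $d$ points in common. Hence $(X,\R_d)$ has VC-dimension at most $d$ for every finite $X\subset\mathbb{R}^2$. Our main result is the following.

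\medskip
\noindent{\bf Theorem 1.} {\em Fix $d\ge2$. For every $\eps>0$ there is a finite set $X\subset\mathbb{Z}^2$ such that every $\eps$-net for $(X,\R_d)$ has at least
$$(d-1-o(1))\,\frac1\eps\ln\frac1\eps$$
points, as $\eps\to0$. In particular, lines in the plane may require $\eps$-nets of size $(1-o(1))\frac1\eps\ln\frac1\eps$.}
\medskip

This exceeds the lower bound of Theorem~A for every $d\ge 2$. The next theorem shows that no range space, geometric or not, has a larger constant.

\medskip
\noindent{\bf Theorem 2.} {\em For fixed $d\ge2$ and $\eps\to0$,
$$f_d(\eps)\le\frac1\eps\left((d-1)\ln\frac1\eps+2d\ln\ln\frac1\eps+O_d(1)\right).$$
Consequently, $f_d(\eps)=(d-1+o(1))\frac1\eps\ln\frac1\eps$.}
\medskip

Let $h_m(\eps)$ be the worst-case size of a smallest $\eps$-net for a finite set in $\mathbb{R}^m$ with half-space ranges.

\medskip
\noindent{\bf Theorem 3.} {\em For fixed $m\ge5$ and $\eps\to0$,
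$$\left\lfloor\frac{m-2}3\right\rfloor-o(1)\le\frac{h_m(\eps)}{\frac1\eps\ln\frac1\eps}\le\left\lfloor\frac{m-2}2\right\rfloor+o(1).$$
In particular, $h_5(\eps)=(1+o(1))\frac1\eps\ln\frac1\eps$.}
\medskip

As in \cite{BSo,BSa,HS}, our point set is a random subset of a grid. The proof in \cite{HS} relies on lines that avoid the entire random set. Our set is so dense that it meets each of the relevant curves many times, and a different argument is needed. We suppose that a small net exists, regard it as a random variable, and reveal its points one at a time.

Several ingredients have precedents. Recovering information about a set from a small sample of it is the principle behind hypergraph containers \cite{BMS,ST}. Setting aside a small core so that the remainder is spread out is familiar from work on sunflowers \cite{ALWZ}. The signed estimator in Lemma~2.6 is of the kind used in population recovery \cite{DRWY}. The upper bounds combine the double sampling of \cite{VC,HW,KPW} with the construction of nets from packings, as in \cite{MDG}.

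\subsection{Organization}

Section 2 is devoted to Theorem 1. In Section 3 we prove a general upper bound and derive Theorems 2 and 3. Section 4 contains further remarks and open questions.

\section{Lines and polynomial curves---Proof of Theorem 1}

Fix $d\ge2$ and $0<\eta<1$, and let $q$ be a sufficiently large integer. In this section asymptotic notation refers to $q\to\infty$, and implied constants may depend on $d$ and $\eta$. Write $[t]=\{1,\dots,t\}$, and put
$$k=\ln q,\qquad \ell=\ln k,\qquad K=\lceil e^{k/\ell}\rceil,\qquad H=\lfloor q/K^d\rfloor,\qquad D=H^{d-1}.$$
Thus $K$ exceeds every fixed power of $k$, while $K=q^{o(1)}$, $H=q^{1-o(1)}$, and $D=q^{d-1-o(1)}$.

We use a grid of Elekes type \cite{El}, namely $V=[K]\times[q+\lceil dq/K\rceil]$. A {\em curve} is a set of the form
$$\{(x,\,a_0+a_1x+\dots+a_{d-1}x^{d-1})\mid x\in[K]\},\qquad a_0\in[q],\quad a_1,\dots,a_{d-1}\in[H].$$
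The family $\cL$ of curves consists of $qD$ subsets of $V$, each of size $K$, and $|V|=(1+o(1))qK$. Two distinct curves share fewer than $d$ points. Every point lies on at most $D$ curves, because it determines $a_0$ from the other coefficients. Likewise, two distinct points lie on at most $D/H$ common curves. We write $L\sim L'$ if $|L\cap L'|\ge2$; this includes the case $L=L'$.

The remaining parameters are
$$n=\lceil qk\ell\rceil,\qquad s=\lfloor(d-1-\eta)qk\rfloor,\qquad B=2k\ell,\qquad \delta=k^{-2},\qquad \rho=\ell^8/k.$$
Let $X$ be a uniformly random $n$-element subset of $V$. Call $X$ {\em balanced} if
$$(1-\eta)n/q\le|X\cap L|\le B\qquad\mbox{for all }L\in\cL.$$
Each $|X\cap L|$ is hypergeometric with mean $(1+o(1))k\ell$. By Chernoff's bound, $X$ fails to be balanced with probability at most $q^de^{-\Omega(k\ell)}=o(1)$.

\medskip
\noindent{\bf Lemma 2.1.} {\em Let $\cE$ be the event that $X$ is balanced and has an $s$-element subset that meets every curve. Then $\Pr(\cE)<1/2$ for all sufficiently large $q$.}

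\medskip
\noindent{\bf Proof of Theorem 1.} Given a small $\eps$, take $q=\lfloor(1-\eta)/\eps\rfloor$. By Lemma~2.1, there is a balanced set $X$ no $s$ points of which meet all curves. Every curve contains at least $(1-\eta)n/q\ge\eps n$ points of $X$. So the size of every $\eps$-net exceeds
$$s=(1-o(1))(1-\eta)(d-1-\eta)\frac1\eps\ln\frac1\eps.$$
Since $\eta$ is arbitrary, the theorem follows. $\Box$
\medskip

The rest of the section proves Lemma~2.1. Suppose, for a contradiction, that $\Pr(\cE)\ge1/2$. For each $X$ in $\cE$, fix an $s$-element set $S=S(X)\subseteq X$ meeting every curve. {\em From now on, probabilities and expectations are conditioned on $\cE$.} Thus $S$ is a random set that always satisfies
\begin{equation}\label{hit}
1\le|L\cap S|\le B\qquad\mbox{for all }L\in\cL.
\end{equation}

There are three steps. First we find a way to reveal most of $S$ so that only $o(q)$ of the revealed points can be foreseen. Then we show that these points miss a large, evenly spread, weighted family of curves. Finally, we show that the rest of $S$ cannot meet all of those curves.

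\subsection{Revealing the net}

For a set $U$, let $U[\theta]$ denote a random subset that contains each element independently with probability $\theta$. Give the points $v\in V$ independent uniform {\em times} $\tau_v\in[0,1]$, independent of $X$. Let $v_1,\dots,v_n$ be the points of $X$ in order of time.

A {\em guessing scheme} reads $v_{i_1},v_{i_2},\dots$ for a fixed sequence of distinct indices $i_1,i_2,\dots$, some of which are {\em marked} in advance. Before reading a point with a marked index, it produces a list of at most $qk^8$ elements of $V$, as a fixed function of the points already read. It {\em succeeds} if every marked point belongs to its list.

\medskip
\noindent{\bf Lemma 2.2.} {\em A guessing scheme with at least $J$ marked indices succeeds with probability at most $2e^{-Jk/(2\ell)}$.}

\medskip
\noindent{\bf Proof.} Without the conditioning on $\cE$, each point read is uniformly distributed over the elements of $V$ not read before. It therefore falls in its list with probability at most $qk^8/(|V|-n)\le K^{-1/2}$, whatever happened earlier. Conditioning on $\cE$ at most doubles the probability of success. $\Box$
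\medskip

A {\em core} is a subset $Z\subseteq S$ chosen as a function of $S$. Given a core, define for fixed sets $Z',T\subseteq V$
$$\pi(v\mid Z',T)=\Pr\big(v\in S\setminus(Z'\cup T)\ \big|\ Z=Z',\ T\subseteq S\big),$$
$$C(Z',T)=\{v\in V\mid\pi(v\mid Z',T)>\delta\}.$$
If the condition has probability zero, we put $\pi=0$. Both $\pi$ and $C$ are deterministic functions of their arguments, and $|C(Z',T)|\le s/\delta$. The next lemma provides a small core such that, even when the core and most other points of $S$ are known, hardly any further point can be predicted.

\medskip
\noindent{\bf Lemma 2.3.} {\em There is a core $Z$ with the following properties.

{\rm(i)} $\Pr(|Z|>s/\ell^4)\le1/q$.

{\rm(ii)} For every $\theta\in[0,1-\rho]$, the random set $T=(S\setminus Z)[\theta]$ satisfies
$$\E\,\big|\{v\in S\setminus Z\mid v\in C(Z,T\setminus\{v\})\}\big|\le2\delta^2s.$$}

\noindent{\bf Proof.} Start with $Z_0=\emptyset$. Suppose that the core $Z_i$ has been defined, and let $C_i$ be the function $C$ associated with it. If $Z_i$ satisfies (ii), stop. Otherwise, let $\alpha_i\le1-\rho$ be a value of $\theta$ for which (ii) fails, let $T=(S\setminus Z_i)[\alpha_i]$, and put
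$$Z_{i+1}=Z_i\cup\big\{v\in S\setminus Z_i\ \big|\ \Pr\big(v\in C_i(Z_i,T\setminus\{v\})\mid S\big)\ge\delta^2\big\}.$$
This is again a function of $S$. The points that were not added contribute at most $\delta^2s$ to the expectation in (ii), so $\E|Z_{i+1}\setminus Z_i|>\delta^2s$. Hence the process stops with a core $Z=Z_t$, where $t\le\delta^{-2}=k^4$.

It remains to prove (i). The idea is that a single sample of $S$ can serve for predictions in all $t$ rounds. Put $\nu=\lceil\log_2(2/\delta^2)\rceil=O(\ell)$ and $\sigma=\rho/\nu$, so that $(1-\sigma)^\nu\ge1-\rho\ge\alpha_i$. For fixed sets $Z',U$, let
$$C_i^+(Z',U)=\left\{v\in V\ \Big|\ \Pr\Big(v\in C_i\big(Z',U[\tfrac{\alpha_i}{1-\sigma}]\big)\Big)\ge\frac{\delta^2}{2\nu}\right\},$$
where the probability refers only to the sampling from $U$. This list has at most $2\nu s/\delta^3\le qk^8$ elements.

Fix a value of $S$ and a point $v\in Z_{i+1}\setminus Z_i$, and let $U=S\setminus(Z_i\cup\{v\})$. Call a set $R\subseteq U$ {\em good} if $v\in C_i^+(Z_i,U\setminus R)$, and let $\beta$ be the probability that $U[\sigma]$ is good. We claim that $\beta\ge1/2$. Take independent copies $R_1,\dots,R_\nu$ of $U[\sigma]$, and let
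$$T'=\big(U\setminus(R_1\cup\dots\cup R_\nu)\big)\big[\alpha_i/(1-\sigma)^\nu\big].$$
Then $T'$ is distributed as $U[\alpha_i]$. Given a single $R_j$, it is distributed as $(U\setminus R_j)[\alpha_i/(1-\sigma)]$. So the probability that $R_j$ is not good and yet $v\in C_i(Z_i,T')$ is at most $\delta^2/(2\nu)$. It follows that
$$\delta^2\le\Pr\big(v\in C_i(Z_i,T')\big)\le\beta^\nu+\delta^2/2.$$
Thus $\beta^\nu\ge\delta^2/2\ge2^{-\nu}$, as claimed.

Keep $S$ fixed. Say that a set $R\subseteq S$ {\em catches} a point $v\in Z_{i+1}\setminus Z_i$ if
$$v\in R\qquad\mbox{and}\qquad v\in C_i^+\big(Z_i,S\setminus(Z_i\cup R)\big).$$
By the claim, $S[\sigma]$ catches each point of $Z$ with probability at least $\sigma/2$. Hence, if $|Z|>s/\ell^4$, some $R\subseteq S$ catches at least $J=\sigma s/(2\ell^4)$ points.

Record the index sets, in the enumeration $v_1,\dots,v_n$, of $S$, of $Z_1,\dots,Z_t$, of $R$, and of the caught points. The number of possible records is at most $\binom ns(3(t+1))^s=e^{O(s\ell)}$. Each record defines a guessing scheme, as follows. It reads the points at the indices recorded for $S\setminus R$, then those for $R\cap Z_1$, then those for $R\cap(Z_2\setminus Z_1)$, and so on. The indices of the caught points are marked. By the time it reaches $R\cap(Z_{i+1}\setminus Z_i)$, it has read both $Z_i$ and $S\setminus(Z_i\cup R)$, so it can use the list $C_i^+(Z_i,S\setminus(Z_i\cup R))$.

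If $|Z|>s/\ell^4$, one of these schemes succeeds. Since $Jk/(2\ell)=s\ell^3/(4\nu)=\Omega(s\ell^2)$, Lemma~2.2 bounds the probability of this by $e^{O(s\ell)-\Omega(s\ell^2)}\le1/q$. $\Box$
\medskip

Fix such a core, and put
$$T_\theta=\{v\in S\setminus Z\mid\tau_v\le\theta\},\qquad\theta_0=1-2\rho,\qquad W_0=S\setminus(Z\cup T_{\theta_0}).$$
We reveal $S\setminus W_0$ as a sequence $z_1,\dots,z_{2s}$. The first $s$ terms are the points of $Z$ in order of time, followed by copies of a dummy symbol $*$. The last $s$ terms are the points of $T_{\theta_0}$ in order of time, again followed by dummies. For $v\in V$, let
$$p_i(v)=\Pr(z_i=v\mid z_1,\dots,z_{i-1}).$$
A point $z_i\neq*$ is {\em foreseen} if $p_i(z_i)>1/(ks)$. Let $F$ be the set of foreseen points.

\medskip
\noindent{\bf Lemma 2.4.} {\em $\E|F|=o(q)$.}

\medskip
\noindent{\bf Proof.} The list $\{v\mid p_i(v)>1/(ks)\}$ is a function of $z_1,\dots,z_{i-1}$, and it has at most $ks\le qk^8$ elements. (For a history of probability zero, take the empty list.) Suppose that $|Z|\le s/\ell^4$ and $|F\cap Z|\ge q/\ell$. Consider the scheme that reads the indices of $Z$ in increasing order, marks those of $F\cap Z$, and uses these lists. It succeeds. The number of schemes of this kind is at most
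$$\sum_{j\le s/\ell^4}\binom nj2^j=e^{O(qk(\ln\ell)/\ell^4)},$$
and each succeeds with probability at most $2e^{-qk/(2\ell^2)}$. Together with Lemma~2.3(i), this gives $\E|F\cap Z|\le q/\ell+O(s/q)=o(q)$.

Now let $i>s$, and consider a history $z_1,\dots,z_{i-1}$ with no dummy after position $s$. It determines $Z$ and $T=\{z_{s+1},\dots,z_{i-1}\}$. Since $|S|=s$ is fixed, this history is equally likely under all values of $S$ that have the given core and contain $T$. Given $S$ and the history, all points of $S\setminus(Z\cup T)$ are equally likely to come next. Therefore, if any points remain,
$$p_i(v)\le\frac{\pi(v\mid Z,T)}{s-|Z|-|T|}.$$
The denominator is at least $|W_0|$. By Lemma~2.3(i) and Chernoff's bound, $|W_0|\ge\rho s$ with probability $1-O(1/q)$. In that case a foreseen point $v=z_i$ satisfies $\pi(v\mid Z,T)>\rho/k\ge\delta$. In other words,
$$v\in S\setminus Z,\qquad\tau_v\le\theta_0,\qquad v\in C(Z,T_{\tau_v}\setminus\{v\}).$$
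Integrating over $\tau_v$ and applying Lemma~2.3(ii), we see that the expected number of points with these three properties is at most $2\delta^2s$. Hence $\E|F\setminus Z|\le2\delta^2s+O(s/q)=o(q)$. $\Box$

\subsection{The curves that survive}

The constant $d-1$ enters in the next lemma.

\medskip
\noindent{\bf Lemma 2.5.} {\em There are weights $w_L\ge0$ $(L\in\cL)$, determined by $z_1,\dots,z_{2s}$, such that

{\rm(a)} $w_L=0$ whenever $L$ meets $S\setminus W_0$;

{\rm(b)} $\sum_{L\ni v}w_L\le1$ for every $v\in V$;

{\rm(c)} $\E\sum_Lw_L\ge\eta q/(5d)$;

{\rm(d)} $\E\sum_{L\sim L'}w_Lw_{L'}\le q^{1-\eta/3}$, where the sum is over ordered pairs.}

\medskip
\noindent{\bf Proof.} Replace each foreseen point of the sequence by $*$, and call the result $z_1',\dots,z_{2s}'$. Let $g_i(v)=p_i(v)$ if $p_i(v)\le1/(ks)$, and $g_i(v)=0$ otherwise. For $A\subseteq V$, we have
$$g_i(A):=\sum_{v\in A}g_i(v)=\Pr(z_i'\in A\mid z_1,\dots,z_{i-1})\le\frac{|A|}{ks}.$$
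In particular, $g_i(L)=o(1/k)$ for every curve $L$.

Put $\kappa=(d-1-\eta/2)k$. A curve $L$ is {\em stopped} if $g_1(L)+\dots+g_i(L)\ge\kappa$ for some $i\le2s$. Let $i_L$ be the least such $i$, and let $i_L=2s$ if there is none. The event $i\le i_L$ is determined by $z_1,\dots,z_{i-1}$. Hence, for every $A\subseteq L$,
$$Y_{L,A}(j)=\prod_{i\le\min(j,i_L)}\frac{\one[z_i'\notin A]}{1-g_i(A)}\qquad(0\le j\le2s)$$
is a nonnegative martingale of mean $1$ with respect to $z_1,z_2,\dots$. By the stopping rule, it never exceeds $e^{\kappa+o(1)}\le2e^\kappa$. Consequently,
\begin{equation}\label{diag}
\E\,Y_{L,A}(j)^2\le2e^\kappa=Dq^{-\eta/2+o(1)}.
\end{equation}

Let $L\ne L'$, $A\subseteq L$, and $A'\subseteq L'$. At step $i$, the product $Y_{L,A}Y_{L',A'}$ is multiplied by a factor whose conditional expectation is $1$ if $i>\min(i_L,i_{L'})$, and otherwise is
$$\frac{1-g_i(A)-g_i(A')+g_i(A\cap A')}{(1-g_i(A))(1-g_i(A'))}\le1+\frac{2|A\cap A'|}{ks}.$$
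Therefore
\begin{equation}\label{off}
\E\,Y_{L,A}(j)Y_{L',A'}(j)\le e^{4|A\cap A'|/k}.
\end{equation}
The right-hand side is at most $2$, and it equals $1$ when $A\cap A'=\emptyset$.

Write $Y_L=Y_{L,L}$ and $\Delta_j(v)=\sum_{L\ni v}Y_L(j)$. We compare $\Delta_j(v)$ with
$$\Delta_j^*(v)=\sum_{L\ni v}Y_{L,L\setminus\{v\}}(j).$$
The mean of $\Delta_j^*(v)$ is at most $D$. By (\ref{off}), two of its terms have nonpositive covariance unless $L\sim L'$. For each $L\ni v$, at most $KD/H$ curves $L'\ni v$ satisfy $L\sim L'$. So (\ref{diag}) and (\ref{off}) give
$$\operatorname{Var}\Delta_j^*(v)\le D(2e^\kappa+KD/H)\le D^2q^{-\eta/3}.$$
Moreover, $\frac{1-g_i(L\setminus\{v\})}{1-g_i(L)}\le1+\frac2{ks}$ for $L\ni v$, whence $\Delta_j(v)\le e^{4/k}\Delta_j^*(v)$. With $D'=e^{4/k}D$ and $x_+=\max(x,0)$, we obtain
\begin{equation}\label{deg}
\E\big(\Delta_j(v)-D'\big)_+\le2Dq^{-\eta/6}\qquad\mbox{for all $j$ and $v$.}
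\end{equation}

Call $Y_L(2s)$ the {\em mass} of $L$. The expected total mass is $qD$. We discard three kinds of curves.

First we discard the stopped curves. By the martingale property,
\begin{align*}
\kappa\,\E\sum_{L\ {\rm stopped}}Y_L(2s)
&\le\sum_{i=1}^{2s}\E\sum_Lg_i(L)Y_L(2s)
=\sum_{i=1}^{2s}\E\sum_Lg_i(L)Y_L(i-1)\\
&=\sum_{i=1}^{2s}\E\sum_{v\in V}g_i(v)\Delta_{i-1}(v)\\
&\le D's+\frac{2s|V|}{ks}\cdot2Dq^{-\eta/6}=(1+o(1))Ds.
\end{align*}
In the last line we used (\ref{deg}) and the fact that $\sum_i\E g_i(V)$, the expected number of terms $z_i'\ne*$, is at most $s$. Since
$$\frac s\kappa\le\frac{d-1-\eta}{d-1-\eta/2}\,q\le\left(1-\frac\eta{2d}\right)q,$$
the remaining curves have expected total mass at least $(\frac\eta{2d}-o(1))qD$.

Next we discard all curves through points $v$ with $\Delta_{2s}(v)>2D$. At such a point, $\Delta_{2s}(v)\le3(\Delta_{2s}(v)-D')$. By (\ref{deg}), the expected loss is at most $6|V|Dq^{-\eta/6}=o(qD)$.

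Finally we discard the curves that meet $F$. The additional loss is at most $2D|F|$, which has expectation $o(qD)$ by Lemma~2.4.

Put $w_L=0$ for the discarded curves, and $w_L=Y_L(2s)/(2D)$ for the others. Then (b) and (c) hold. A curve of positive weight is not stopped, so it contains no $z_i'$. It also avoids $F$, which proves (a). By (\ref{diag}) and (\ref{off}), the expectation in (d) is at most
$$(2D)^{-2}\,qD\,(2e^\kappa+2K^2D/H)\le q^{1-\eta/3}.\qquad\Box$$

\subsection{The last points of the net}

By (\ref{hit}) and Lemma~2.5(a), every curve of positive weight meets $W_0$. This is not yet a contradiction: the total weight is of order $q$, whereas $|W_0|$ is of order $q\ell^8$. We therefore reveal $o(q)$ further points, in $r=\lceil\ell^{10}\rceil$ rounds. For $0\le j\le r$, put
$$\theta_j=\theta_0+\frac j{k\ell r}\le1-\rho,\qquad W_j=S\setminus(Z\cup T_{\theta_j}).$$
Let $\cG_j$ be the $\sigma$-algebra generated by $z_1,\dots,z_s$ and by the points of $T_{\theta_j}$ together with their times. The weights $w_L$ are $\cG_0$-measurable. As in the proof of Lemma~2.4, the observed data have the same likelihood under all values of $S$ consistent with them. Hence
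$$\pi_j(v):=\Pr(v\in W_j\mid\cG_j)=\pi(v\mid Z,T_{\theta_j}).$$
It follows from (\ref{hit}) that
\begin{equation}\label{post}
\sum_{v\in L}\pi_j(v)\le B\qquad\mbox{for all }L\in\cL.
\end{equation}
Let $Q_j=C(Z,T_{\theta_j})=\{v\mid\pi_j(v)>\delta\}$. By Lemma~2.3(ii), we have $\delta\,\E|Q_j|\le\E|Q_j\cap W_j|\le2\delta^2s$, so that
\begin{equation}\label{Q}
\E|Q_j|=O(q/k).
\end{equation}

Set $w_L^{(j)}=w_L$ if $L$ avoids $(W_0\setminus W_j)\cup Q_1\cup\dots\cup Q_j$, and $w_L^{(j)}=0$ otherwise. These weights are $\cG_j$-measurable and nonincreasing in $j$. If $w_L^{(j)}>0$, then $L\cap S=L\cap W_j$. Define
$$\Psi_j=\E\sum_Lw_L^{(j)}\,\delta^{|L\cap S|}.$$

\noindent{\bf Lemma 2.6.} {\em For $1\le j\le r$, we have $\Psi_j\le\frac12\Psi_{j-1}+q^{1-\eta/7}$.}

\medskip
\noindent{\bf Proof.} For $v\in V$, let
$$\phi(v)=\sum_{L\ni v}w_L^{(j-1)}\,\delta^{|(L\setminus\{v\})\cap S|}.$$
By Lemma~2.5(b), $\phi(v)\in[0,1]$. We first show that $\phi$ is nearly determined by $\cG_j$.

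Given $S$ and $\cG_{j-1}$, the newly revealed set $U=T_{\theta_j}\setminus T_{\theta_{j-1}}$ is distributed as $W_{j-1}[u]$, where
$$u=\frac{\theta_j-\theta_{j-1}}{1-\theta_{j-1}}\ge\frac1{2\rho k\ell r}\ge\ell^{-20}.$$
Define $\xi$ by $1-u+u\xi=\delta$. Then $|\xi|\le1/u\le\ell^{20}$. The quantity
$$\hat\phi(v)=\sum_{L\ni v}w_L^{(j-1)}\,\xi^{|(L\setminus\{v\})\cap U|}$$
is $\cG_j$-measurable. Given $S$ and $\cG_{j-1}$, its expectation is exactly $\phi(v)$, and the terms belonging to $L$ and $L'$ are independent unless $L\sim L'$.

Let $N=\lceil k/\sqrt\ell\,\rceil$, and let $\mathcal A$ be the event that $|L\cap W_0|\le N$ for all curves $L$. This event is determined by $S$ and $\cG_0$. Given $S$, the points of $S\setminus Z$ belong to $W_0$ independently with probability $2\rho$. So, by (\ref{hit}), $\mathcal A$ fails with probability at most
$$qD\,(2e\rho B/N)^N\le q^dk^{-N/2}\le1/q.$$
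On $\mathcal A$, the conditional variance of $\hat\phi(v)$ is at most
$$\ell^{40N}\sum_{L\sim L',\ v\in L\cap L'}w_Lw_{L'},$$
and $\ell^{40N}=q^{o(1)}$. Each pair $L,L'$ occurs here for at most $K$ points $v$. Let $\tilde\phi(v)$ be the point of $[0,1]$ nearest to $\hat\phi(v)$. The Cauchy--Schwarz inequality and Lemma~2.5(d) give
\begin{equation}\label{est}
\E\sum_{v\in V}|\tilde\phi(v)-\phi(v)|\le\left(|V|\,K\,\ell^{40N}q^{1-\eta/3}\right)^{1/2}+\frac{|V|}q\le q^{1-\eta/7}.
\end{equation}

Since $\tilde\phi$ and $Q_j$ are $\cG_j$-measurable,
$$\E\sum_{v\in W_j\setminus Q_j}\tilde\phi(v)=\E\sum_{v\in V\setminus Q_j}\pi_j(v)\tilde\phi(v).$$
Applying (\ref{est}) on both sides, we get
\begin{equation}\label{key}
\E\sum_{v\in W_j\setminus Q_j}\phi(v)\le\E\sum_{v\in V\setminus Q_j}\pi_j(v)\phi(v)+2q^{1-\eta/7}.
\end{equation}

Now we use that $S$ meets every curve. If $w_L^{(j)}>0$, then $L$ contains a point $v\in W_j\setminus Q_j$, and $L$ contributes $w_L^{(j)}\delta^{|L\cap S|-1}$ to $\phi(v)$. So the left-hand side of (\ref{key}) is at least $\Psi_j/\delta$.

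For the right-hand side, fix a curve $L$. We apply (\ref{post}) to its points outside $S$, and the bound $\pi_j(v)\le\delta$ to its at most $B$ points in $S\setminus Q_j$. This gives
$$\sum_{v\in L\setminus Q_j}\pi_j(v)\,\delta^{|(L\setminus\{v\})\cap S|}\le B\delta^{|L\cap S|}+B\delta\cdot\delta^{|L\cap S|-1}=2B\delta^{|L\cap S|}.$$
Thus (\ref{key}) implies $\Psi_j/\delta\le2B\Psi_{j-1}+2q^{1-\eta/7}$. As $2B\delta=4\ell/k\le1/2$, the lemma follows. $\Box$

\medskip
\noindent{\bf Proof of Lemma 2.1.} By Lemma~2.5(b), $\Psi_0\le|V|/K\le2q$. Iterating Lemma~2.6, we obtain
\begin{equation}\label{up}
\Psi_r\le2^{1-r}q+2q^{1-\eta/7}\le qe^{-\Omega(\ell^{10})}.
\end{equation}
On the other hand, $\E|W_0\setminus W_r|\le s/(k\ell)=o(q)$, and $\sum_{j=1}^r\E|Q_j|=o(q)$ by (\ref{Q}). Parts (b) and (c) of Lemma~2.5 therefore give
$$\Lambda:=\E\sum_Lw_L^{(r)}=\Omega(q),$$
while parts (a) and (b) give
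$$\E\sum_Lw_L^{(r)}|L\cap S|\le\E|W_0|\le2\rho s=O(q\ell^8).$$
By Jensen's inequality for the convex function $x\mapsto\delta^x$,
$$\Psi_r\ge\Lambda\,\delta^{2\rho s/\Lambda}\ge qe^{-O(\ell^9)}.$$
For large $q$ this contradicts (\ref{up}). Hence $\Pr(\cE)<1/2$. $\Box$

\section{Upper bounds and half-spaces---Proofs of Theorems 2 and 3}

In this section we identify each range with its trace on $X$, write $\mu(R)=|R|/|X|$, and put $k=\ln\frac1\eps$. A family of ranges is {\em $\gamma$-separated} if $\mu(P\triangle P')>\gamma$ for any two distinct members $P,P'$. We use two classical facts about spaces of VC-dimension at most $d$. By the Sauer--Shelah lemma, the ranges cut out at most $(t+1)^d$ subsets of any $t$-element set. By Haussler's packing lemma \cite{Ha}, a $\gamma$-separated family has $O_d(\gamma^{-d})$ members.

\medskip
\noindent{\bf Lemma 3.1.} {\em Let $(X,\R)$ have VC-dimension at most $d$, and suppose that $\mu(R)\ge\eps$ for all $R\in\R$. Let $\lambda\ge1$ and $M=\lceil2\lambda\rceil$, and let $\cP\subseteq\R$ be a maximal $\frac\eps{2M}$-separated family. Then all ranges can be met by a subset of $X$ of size at most
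$$\frac\lambda\eps+O_d\big(|\cP|\lambda^de^{-\lambda}\big).$$}

\noindent{\bf Proof.} For $P\in\cP$, let $\R_P=\{R\in\R\mid\mu(R\triangle P)\le\frac\eps{2M}\}$. By maximality, these families cover $\R$. Each member of $\R_P$ contains all but at most a $\frac1{2M}$ fraction of $P$.

Let $a_j$ be the probability that $j$ independent uniform points of $P$ all avoid some member $R$ of $\R_P$. Clearly $a_j$ is nonincreasing. When this event occurs, $M$ further independent points of $P$ all lie in $R$ with probability at least $1/2$. In that case some range contains precisely the last $M$ terms of the combined sample. The ranges determine at most $(j+M+1)^d$ sets of positions in this sample, and its distribution is invariant under permutations. Hence
$$a_j\le2(j+M+1)^d\Big/\binom{j+M}j.$$
With $A=2(2M+1)^d$, this gives $a_j\le A\,j!/M^j$ for $j\le M$, and $a_j\le a_M\le A2^{-M}\le Ae^{-\lambda}$ for $j>M$.

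Now sample independent uniform points of $X$, their number being Poisson with mean $\lambda/\eps$. The number falling in $P$ is Poisson with mean at least $\lambda$. Since $a_j$ is nonincreasing, the sample misses some member of $\R_P$ with probability at most
$$\sum_{j\ge0}e^{-\lambda}\frac{\lambda^j}{j!}\,a_j\le Ae^{-\lambda}\sum_{j\le M}\left(\frac\lambda M\right)^j+Ae^{-\lambda}\le3Ae^{-\lambda}.$$
For each $P$ for which this happens, add a $\frac12$-net for $(P,\R)$. By \cite{HW}, there is one with $O_d(1)$ points, and it meets every member of $\R_P$. The resulting set meets all ranges, and its expected size obeys the stated bound. $\Box$

\medskip
\noindent{\bf Proof of Theorem 2.} Apply Lemma~3.1 to the ranges of measure at least $\eps$, with $\lambda=(d-1)k+2d\ln k$. By the packing lemma, $|\cP|=O_d((k/\eps)^d)$. The second term in Lemma~3.1 is then
$$O_d\big(\eps^{-d}k^{2d}e^{-\lambda}\big)=O_d(1/\eps).$$
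This proves the upper bound. The matching lower bound is Theorem~1. $\Box$

\medskip
\noindent{\bf Proof of Theorem 3.} For the lower bound, let $d=\lfloor(m+1)/3\rfloor\ge2$, and embed the plane in $\mathbb{R}^{3d-1}\subseteq\mathbb{R}^m$ by
$$(x,y)\mapsto(x,x^2,\dots,x^{2d-2},\ y,xy,\dots,x^{d-1}y,\ y^2).$$
If $p$ is a polynomial of degree less than $d$, then $(y-p(x))^2$ is an affine function of the new coordinates. So the inequality $(y-p(x))^2\le0$ defines a half-space whose preimage is the graph of $p$. Theorem~1 now gives the lower bound, with the constant $d-1=\lfloor(m-2)/3\rfloor$.

For the upper bound, we may assume that $\eps|X|\ge1$, since otherwise $X$ itself is a small enough net. By perturbing and then translating a half-space, we see that every range of measure at least $\eps$ contains a range with exactly $\lceil\eps|X|\rceil$ points. It suffices to meet these ranges, whose measure is at most $2\eps$. Apply Lemma~3.1 to them, with VC-dimension at most $m+1$ and $\lambda=(\lfloor m/2\rfloor-1+\eta)k$, where $\eta>0$ is fixed.

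We bound $|\cP|$ by a weak form of the shallow packing lemma \cite{DEG}, whose short proof we include. By Haussler's lemma, $\ln|\cP|=O(k)$. Take $t=\lceil ck^2/\eps\rceil$ independent uniform points of $X$, where $c$ is a large constant. By the union bound and Chernoff's bound, with positive probability the members of $\cP$ have distinct traces on this sample, each of size at most $4\eps t=O(k^2)$. Clarkson and Shor \cite{CS} proved that half-spaces cut out $O_m(t^{\lfloor m/2\rfloor}j^{\lceil m/2\rceil})$ subsets of size at most $j$ from a set of at most $t$ points in $\mathbb{R}^m$, for $j\ge1$. Hence $|\cP|\le\eps^{-\lfloor m/2\rfloor}k^{O(1)}$.

The second term in Lemma~3.1 is therefore at most $\eps^{-1+\eta}k^{O(1)}=o(1/\eps)$. Since $\eta$ is arbitrary, the upper bound follows. $\Box$

\section{Concluding remarks}

\noindent{\bf 1.} The difficulty in Theorem~1 lies in making the example geometric. An abstract space with constant close to $d-1$ is much easier to obtain, because each range can be given its own randomness. Take the $p^d$ graphs of polynomials of degree less than $d$ over $\mathbb{F}_p$, and replace each graph $L$ by an independent copy of $L[\eta]$. (Random subsets of the lines of a finite plane were used in a similar way by Alon \cite{Al2}.) The VC-dimension is at most $d$, and with high probability all ranges have measure at least $\eps=(1-\eta)\eta/p$. By convexity, a fixed set of $s$ points meets all ranges with probability at most $\exp(-p^d(1-\eta)^{s/p})$. For $s=\lfloor(d-1-\eta)p\ln p/\ln\frac1{1-\eta}\rfloor$ this is at most $\exp(-p^{1+\eta})$, and a union bound over the at most $p^{2s}$ sets applies.

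\medskip
\noindent{\bf 2.} In \cite{PT}, the number of points can be arbitrarily large for a given $\eps$. For lines this is impossible: if $|X|>5/\eps^2$, then by inclusion--exclusion fewer than $2/\eps$ lines contain $\eps|X|$ points of $X$. For strips in the plane and for half-spaces, however, our lower bounds hold for arbitrarily large sets. As in \cite{Al,PT}, one thickens the ranges slightly and replaces all points by small clusters of equal size.

\medskip
\noindent{\bf 3.} Our proof gives nothing for {\em weak} $\eps$-nets, which may use points outside $X$. Indeed, a single column of $V$ has only $(1+o(1))q$ points and meets every curve in $\cL$. We do not know whether weak $\eps$-nets for lines may require $\Omega\left(\frac1\eps\ln\frac1\eps\right)$ points.

\medskip
\noindent{\bf 4.} Theorem~3 determines the constant for half-spaces only in $\mathbb{R}^5$. Its upper bound also holds for $m=4$, with the same proof, and gives $h_4(\eps)\le(1+o(1))\frac1\eps\ln\frac1\eps$. By \cite{PT}, this is the right order of magnitude. We have not determined the constant for $m=4$ or for $m\ge6$.

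\end{document}
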